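\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
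\numberwithin{equation}{section}

\begin{document}

\title{Motivic classes for typical abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The motivic action conjecture of Horawa and Prasanna for Siegel modular forms of weight two presupposes that the adjoint motive $\Sym^2H^1(A)(1)$ of an abelian surface $A$ over $\Q$ carries an integral motivic cohomology class with non-zero regulator. We construct such classes for a two-parameter family of abelian surfaces with no extra endomorphisms. For infinitely many of these surfaces, we prove the surjectivity half of Beilinson's conjecture for $H^3_{\M}(A^m,\Q(2))$ and every $m$. Without the integrality condition, we obtain a non-zero regulator for a set of surfaces over $\Q$ which is Zariski dense in the Siegel threefold. We also prove the Hodge-$\D$-conjecture for $\CH^2(A^m,1)$ for Jacobians of every dimension with no extra endomorphisms. In contrast, the regulator of the adjoint motive vanishes for a very general abelian variety of dimension at least two.
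\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Following Prasanna and Venkatesh~\cite{PV}, Horawa and Prasanna~\cite{HP} conjecture that a piece of $\CH^2(A\times A,1)$ acts on the coherent cohomology of the Siegel modular form attached to an abelian surface $A$ over $\Q$. The action is defined by inverting Beilinson's regulator, so the conjecture has no content unless this regulator is non-zero. The cases treated unconditionally in~\cite{HP} come from $\operatorname{GL}_2$. The surfaces of main interest are the \emph{typical} ones, for which $\End(A_{\overline\Q})=\Z$. To our knowledge, no non-zero element of the relevant group was known for any typical surface.

In this paper we construct such elements. There are three kinds of results, all unconditional.
\begin{enumerate}
\item We produce integral classes with non-zero regulator in a two-parameter family of typical surfaces over $\Q$ (Theorem~\ref{thm:A}). In a subfamily, we produce as many integral classes in $\CH^2(A^m,1)$ as Beilinson predicts (Theorem~\ref{thm:B}).
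\item We show that the regulator is non-zero on a Zariski dense set of rational points of the Siegel threefold (Theorem~\ref{thm:C}), although it is zero at the generic point (Theorem~\ref{thm:D}).
\item In every dimension, we find typical abelian varieties for which the regulator over $\overline\Q$ is surjective (Theorem~\ref{thm:E}).
\end{enumerate}

\subsection{The adjoint motive}

For an abelian variety $A$ over a subfield of $\C$, put
\[
H^1_\M(A):=H^1_\M\bigl(\Sym^2H^1(A)(1),\Q(1)\bigr).
\]
If $A$ is a surface over $\Q$, let $H^1_\M(A)_\Z$ be the subspace of integral classes and let $H^1_\D(A)$ be the corresponding Deligne cohomology group over $\R$. The latter is a real line \cite[\S4.3]{HP}. The standing assumption \cite[Hypothesis 3.3]{HP}, which is part of Beilinson's conjecture~\cite{Bei}, says that
\begin{equation}\label{eq:reg}
r_\D\colon H^1_\M(A)_\Z\otimes\R\longrightarrow H^1_\D(A)
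\end{equation}
is an isomorphism.

For integers $a\neq-1$ and $b\neq0$, consider
\begin{equation}\label{eq:family}
\begin{gathered}
C_{a,b}\colon\quad y^2=g(x)\bigl(b\,g(x)+h(x)\bigr),\\
g=x(x-1)(2x-1),\qquad h=(9a+5)x(x-1)+2a+1 .
\end{gathered}
\end{equation}
Call $(a,b)$ \emph{admissible} if this sextic is separable and $4b^2-1$ is a quadratic non-residue modulo every prime dividing $2a+1$. Let $A_{a,b}$ be the Jacobian of $C_{a,b}$.

\begin{thmx}\label{thm:A}
For every admissible pair there is an explicit class $\xi_{a,b}\in H^1_\M(A_{a,b})_\Z$. For each $a\neq-1$ there are infinitely many admissible $b$, and for all but finitely many of them $A_{a,b}$ is typical and $r_\D(\xi_{a,b})\neq0$.

Hence \eqref{eq:reg} is surjective for a set of typical abelian surfaces over $\Q$ which is Zariski dense in a hypersurface of the Siegel threefold.
\end{thmx}

\subsection{The explicit classes}

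Let $D^\pm\subseteq C_{a,b}\times C_{a,b}$ be the closures of the curves
\[
x_1\neq x_2,\qquad \frac{h(x_1)}{g(x_1)}=\frac{h(x_2)}{g(x_2)},\qquad \frac{y_1}{g(x_1)}=\pm\frac{y_2}{g(x_2)} .
\]
With $r=2x_1x_2-x_1-x_2+1$, the class is
\begin{equation}\label{eq:class}
\xi_{a,b}=(D^+,u)-(D^-,u),\qquad u=\frac{(3a+2)r-(a+1)(1-x_1+x_2)}{(3a+2)r-(a+1)(1+x_1-x_2)} .
\end{equation}
Put $\omega_1=dx/y$ and $\omega_2=x\,dx/y$. Up to a factor $2\pi i$, the natural generator of $H^1_\D$ in~\cite{HP} is
\begin{equation}\label{eq:delta}
\delta=\omega_1\otimes\overline{\omega}_2+\overline{\omega}_2\otimes\omega_1-\omega_2\otimes\overline{\omega}_1-\overline{\omega}_1\otimes\omega_2 .
\end{equation}
We show that, for fixed $a$ and $|b|\to\infty$,
\begin{equation}\label{eq:asymp}
\int_{D^+}\log|u|\,\delta-\int_{D^-}\log|u|\,\delta=-128\pi i\,\frac{(\log|b|)^2}{|b|}+O\Bigl(\frac{\log|b|}{|b|}\Bigr).
\end{equation}
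Suppose that $A_{a,b}$ corresponds to a paramodular form, as conjectured in~\cite{BK}. Then \cite{HP} predicts that the Whittaker-normalized class of this form in coherent $H^1$ becomes rational on dividing by the integral \eqref{eq:asymp} and an elementary factor.

When $a=0$ we can treat all of $H^2(A\times A)$.

\begin{thmx}\label{thm:B}
For all but finitely many even $b$, the surface $A=A_{0,b}$ is typical, and Beilinson's map
\[
\bigl(H^3_\M(X,\Q(2))_\Z\oplus\NS(X)_\Q\bigr)\otimes\R\longrightarrow H^3_\D(X_\R,\R(2))
\]
is surjective for $X=C_{0,b}\times C_{0,b}$ and for every power $X=A^m$. In particular, $H^3_\M(C_{0,b}\times C_{0,b},\Q(2))_\Z$ has dimension at least three.
\end{thmx}

\begin{remark}
We do not prove the motivic action conjecture for these surfaces. We prove the surjectivity of \eqref{eq:reg}, but not its injectivity, and we do not relate the integral \eqref{eq:asymp} to the adjoint $L$-value.
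\end{remark}

\subsection{Variation in moduli}

If integrality is not required, the construction reaches many more surfaces.

\begin{thmx}\label{thm:C}
The typical genus two Jacobians $A$ over $\Q$ for which $r_\D\colon H^1_\M(A)\otimes\R\to H^1_\D(A)$ is surjective are Zariski dense in the Siegel threefold.
\end{thmx}

These classes live on infinitely many hypersurfaces. The next result shows that they cannot be put in a single family, and that the two parameters of Theorem~\ref{thm:A} cannot be increased to three.

\begin{thmx}\label{thm:D}
Let $A$ be a principally polarized complex abelian variety of dimension $n\geq2$ whose moduli point lies on no proper closed subvariety defined over $\overline\Q$. Then the regulator vanishes on $H^1_\M(A)$.
\end{thmx}

\subsection{Higher dimension}

Beilinson's Hodge-$\D$-conjecture predicts that
\begin{equation}\label{eq:hodgeD}
\CH^2(X,1)\otimes\R\longrightarrow H^{1,1}(X(\C),\R(1))
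\end{equation}
is surjective for every smooth projective $X$ over $\overline\Q\subseteq\C$. By Theorem~\ref{thm:D}, the analogous statement over $\C$ is false for the square of a very general abelian variety of dimension at least two.

\begin{thmx}\label{thm:E}
Let $n\geq2$. For every sufficiently small $\epsilon\in\overline\Q^\times$, the map \eqref{eq:hodgeD} is surjective for all powers of the Jacobian of
\[
y^2=x^{2n+1}+\epsilon x^{2n}-1 .
\]
This Jacobian is typical for infinitely many such $\epsilon\in\Q$.
\end{thmx}

\subsection{Overview of the proofs}

The known classes on the square of a general genus two curve are built from the diagonal. They are therefore invisible in $\Sym^2H^1$, where the exchange of the factors acts by $-1$. We replace the diagonal by another correspondence. Writing the sextic as a product of two cubics gives a map $\lambda\colon\PP^1\to\PP^1$ of degree three. The off-diagonal part $Q$ of $\{\lambda(x_1)=\lambda(x_2)\}$ has genus one, and its preimage in $C\times C$ splits into two components. A linear relation in $\operatorname{Pic}(Q)$ between pairs of Weierstrass points then gives a class, and antisymmetric relations give classes in $\Sym^2H^1$.

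For Theorem~\ref{thm:A} the relation comes from a point of order two, and for Theorem~\ref{thm:C} from two dependent rational points. In both cases we detect the regulator by letting the two cubics collide. Integrality follows from two local criteria, one geometric and one Galois-theoretic, which are combined by a theorem of Scholl. For Theorem~\ref{thm:E} the analogue of $Q$ is rational, so that there are many relations. Theorem~\ref{thm:D} reduces to a system of differential equations on the Siegel upper half space.

\subsection{Comparison with previous work}

Classes on products of modular curves go back to Beilinson~\cite{Bei}. Collino~\cite{Col} constructed classes on hyperelliptic Jacobians, which lie in $\wedge^2H^1$. The closest work to ours is that of A'Campo, Bekki and Horawa~\cite{ABH}. They study the integrality of such classes in genus two, and prove by a certified computation that two of them are integral and independent for 41 curves. They expect the same in an infinite family. The two classes in $\wedge^2H^1$ used for Theorem~\ref{thm:B} are of this known type, and we prove their independence in a different infinite family. The classes in $\Sym^2H^1$ are the new ingredient.

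Pairs of curves meeting in two points were used by M\"uller-Stach~\cite{MS}, and by Chen and Lewis~\cite{CL1}, who proved by degeneration that \eqref{eq:hodgeD} is surjective for general K3 surfaces and general abelian surfaces $X$. Their theorem concerns $H^2(A)=\wedge^2H^1(A)$, not $A\times A$. Nemoto and Sato~\cite{NS} construct cycles on quotients of products of hypergeometric curves, using their automorphisms. Our combination of integrality and a limit formula follows the pattern established for $K_2$ of curves by Dokchitser--de~Jeu--Zagier~\cite{DJZ} and Liu--de~Jeu~\cite{LJ}. Theorem~\ref{thm:D} uses the infinitesimal method of Green, Voisin and Nori; see \cite{Nor,MS,CL2} for vanishing theorems of the same kind.

\section{Preliminaries: Motivic cohomology of the square of a curve}

\subsection{Cycles and regulators}

Let $X$ be a smooth projective surface over $k\subseteq\C$. Elements of $H^3_\M(X,\Q(2))=\CH^2(X,1)_\Q$ are represented by sums $\xi=\sum(D_i,u_i)$ of curves with rational functions such that $\sum\dv(u_i)=0$. For a closed $(1,1)$-form $\eta$, put
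\[
R(\xi,\eta)=\sum_i\int_{D_i(\C)}\log|u_i|\,\eta .
\]
Under Poincar\'e duality, $r_\D(\xi)$ is the functional $(2\pi i)^{-1}R(\xi,-)$.

Let $C\colon y^2=f(x)$ be a hyperelliptic curve with involution $\iota$ and Jacobian $A$. Let $X=C\times C$, and let $\sigma$ exchange the factors. We write $\omega\otimes\omega'$ for $p_1^*\omega\wedge p_2^*\omega'$, so that $\sigma^*(\omega\otimes\omega')=-\omega'\otimes\omega$. The projector $(1-\iota)/2$ cuts out the Chow motive $h^1(C)\cong h^1(A)$. Thus $H^1_\M(A)$ is the subspace of $H^3_\M(X,\Q(2))$ on which $\iota\times1$, $1\times\iota$ and $\sigma$ all act by $-1$.

The motive $h^2(A^m)$ is a direct sum of summands of $h^1(C)\otimes h^1(C)$. The remaining two K\"unneth components of $H^2(X)$ are spanned by the classes of the fibres. So it suffices to prove Theorems~\ref{thm:B} and~\ref{thm:E} for the summand $H^1\otimes H^1$.

\subsection{Integral classes}

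We use the integral subspace defined by Scholl~\cite{Sch1}, which is functorial for Chow motives. Suppose that $k=\Q$. Say that $\xi$ is \emph{unramified at $p$} if, for every $\ell\neq p$, its image in $H^1(\Q,H^2(X_{\overline\Q},\Q_\ell(2)))$ vanishes on the inertia group at $p$.

\begin{theorem}[{Scholl \cite[Theorem 1.1 and \S2]{Sch2}}]\label{thm:scholl}
Let $X=C\times C$ and $\xi\in H^3_\M(X,\Q(2))$.
\begin{enumerate}
\item The class $\xi$ is integral if and only if it is unramified at every prime.
\item Let $\mathcal O$ be the local ring of a number field $K$ at a prime above $p$. If $\xi_K$ comes from $K_1\otimes\Q$ of a regular proper flat model of $X_K$ over $\mathcal O$, then $\xi$ is unramified at $p$.
\end{enumerate}
\end{theorem}

\section{Definition of the classes}

\subsection{Split correspondences}

Let $Q$ be the normalization of a geometrically irreducible curve in $\PP^1\times\PP^1$, with non-constant coordinates $x_1,x_2$. Assume that $f(x_2)=\theta^2f(x_1)$ for some $\theta\in k(Q)$, and that $f(x_1)$ has a simple zero. The preimage of $Q$ in $C\times C$ is then the union of two curves
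\[
D^\pm\colon\quad y_2=\pm\theta y_1,
\]
each birational to the same double cover of $Q$. Call a point of $Q$ \emph{special} if $x_1$ and $x_2$ are both roots of $f$ there.

\begin{definition}
For $u\in k(Q)^\times$ with divisor supported on special points, put
\[
\xi(u)=(D^+,u)-(D^-,u).
\]
\end{definition}

The involution $1\times\iota$ exchanges $(D^+,u)$ and $(D^-,u)$ and fixes the points above special points. Hence the divisors cancel, and $\xi(u)\in\CH^2(X,1)$. Both $\iota\times1$ and $1\times\iota$ act on $\xi(u)$ by $-1$. If $\eta$ is a combination of forms $\omega\otimes\overline{\omega}'$ and $\overline{\omega}\otimes\omega'$ with $\omega,\omega'$ holomorphic, then $\eta|_{D^+}$ descends to an integrable form $\eta_Q$ on $Q$, and
\begin{equation}\label{eq:four}
R(\xi(u),\eta)=4\int_{Q(\C)}\log|u|\,\eta_Q .
\end{equation}
When $Q$ is the diagonal, $\xi(u)$ is a form of Collino's class.

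\subsection{Pencils of cubics}\label{sec:pencil}

Let $g,h\in\Q[x]$ be coprime, with $g$ separable of degree three and $\deg h\leq3$. Assume that $\lambda=g/h$ has four distinct critical points on $\PP^1$. Consider the curves
\[
C_t\colon\quad y^2=g(g+th)=g^2(1+t/\lambda),
\]
which have genus two for all but finitely many $t$. Let $Q$ be the normalization of the off-diagonal part of $\{\lambda(x_1)=\lambda(x_2)\}$. It is the Galois closure of $\lambda$, with group $S_3$, and it has genus one. We apply the construction with $\theta=g(x_2)/g(x_1)$. The involution $\sigma$ preserves $D^+$ and $D^-$. Therefore
\begin{equation}\label{eq:odd}
\xi(u)\in H^1_\M(\operatorname{Jac}C_t)\qquad\text{if }u\circ\sigma=u^{-1}.
\end{equation}

\begin{proposition}\label{prop:typical}
The Jacobian of $C_t$ is typical for all but finitely many $t\in\Q$.
\end{proposition}

\begin{proof}
Fix a smooth member $C=C_t$. Join $-t$ to the four critical values of $\lambda$ by arcs which avoid $0$ and meet only at $-t$. Above each arc there is one path through the critical point, and it joins two of the three roots of $g+th$. The preimages of these four paths in $C$ are vanishing cycles $c_1,\dots,c_4$ of the pencil.

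The complement of the arcs is a disc containing $0$. Its preimage under $\lambda$ consists of three discs, each containing one root of $g$, so its preimage in $C$ also consists of three discs. Hence the preimage of the arcs carries $H_1(C)$. This graph retracts onto $\bigcup c_i$, whose $\iota$-anti-invariant cycles are spanned by the $c_i$. So the $c_i$ span $H_1(C,\Q)$.

Two of the paths with different pairs of endpoints have exactly one endpoint in common, and the corresponding cycles have intersection number $\pm1$. Not all four pairs are equal, since the monodromy of $\lambda$ is transitive. So the intersection graph of the $c_i$ is connected.

By the Picard--Lefschetz formula, the Lie algebra of the geometric monodromy group contains the operators $v\mapsto\langle v,c_i\rangle c_i$. A non-zero invariant subspace contains one $c_i$, hence all of them. Thus this Lie algebra acts absolutely irreducibly.

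By Cadoret--Tamagawa \cite[Theorem 1.1]{CT}, for an abelian scheme over a curve over $\Q$, the $\ell$-adic Galois image at all but finitely many rational points is open in the image of the fundamental group. At such a point, every geometric endomorphism commutes with the above Lie algebra, and is therefore a scalar.
\end{proof}

\subsection{A limit formula}

Write $dA$ for Lebesgue measure in the coordinate $\lambda$.

\begin{lemma}\label{lem:limit}
Let $Y$ be a compact Riemann surface and $\lambda\colon Y\to\PP^1$ a map which is unramified over $0$. Let $\Omega$ be a $2$-form and $G$ a function, both smooth away from $\lambda^{-1}(0)$. Suppose that near each $P\in\lambda^{-1}(0)$,
\[
\Omega=\bigl(c_P+O(|\lambda|)\bigr)\frac{dA}{|\lambda|^2},\qquad G=n_P\log|\lambda|+O(1).
\]
Put $\Omega_t=\Omega/|1+t/\lambda|$ and $L=\log|t|^{-1}$. Then, as $t\to0$,
\[
\int_Y\Omega_t=2\pi L\sum_Pc_P+O(1),\qquad \int_YG\,\Omega_t=-\pi L^2\sum_Pn_Pc_P+O(L).
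\]
\end{lemma}

\begin{proof}
Away from fixed small discs $|\lambda|<r_0$ around the points $P$, both integrals are bounded. So are the contributions of the terms $O(|\lambda|)$. It remains to integrate $(\log|\lambda|)^j\,dA/|\lambda(\lambda+t)|$ over such a disc, for $j=0,1$. By rescaling, the region $|\lambda|\leq2|t|$ contributes $O(L^j)$. Elsewhere $|\lambda+t|^{-1}=|\lambda|^{-1}(1+O(|t/\lambda|))$, and we obtain $2\pi\int_{2|t|}^{r_0}(\log r)^j\,dr/r+O(L^j)$.
\end{proof}

Return to the pencil of Section~\ref{sec:pencil}. Let $\delta_t$ be the form on $Q$ induced by the form \eqref{eq:delta} on $C_t\times C_t$.

\begin{corollary}\label{cor:limit}
Let $e_1\neq e_2$ be real roots of $g$. Let $G$ be a harmonic function on $Q(\C)$ with logarithmic singularities along the divisor $[(e_1,e_2)]-[(e_2,e_1)]$. Then
\[
\int_QG\,\delta_t=8\pi i\kappa L^2+O(L),\qquad\kappa=\frac{e_2-e_1}{g'(e_1)g'(e_2)}\neq0 .
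\]
\end{corollary}

\begin{proof}
On $D^+$ we have $y_1\overline{y}_2=g(x_1)\overline{g(x_2)}\,|1+t/\lambda|$. Hence $\delta_t=\Omega_t$, where
\[
\Omega=\Theta-\overline\Theta,\qquad\Theta=(\overline{x}_2-x_1)\,\frac{dx_1}{g(x_1)}\wedge\overline{\left(\frac{dx_2}{g(x_2)}\right)} .
\]
This form is smooth away from $\lambda=0$, because $dx/g$ and $x\,dx/g$ are regular at infinity. Near $(e_1,e_2)$ the polar part of $dx_j/g(x_j)$ is $g'(e_j)^{-1}d\lambda/\lambda$. Since $d\lambda\wedge d\overline\lambda=-2i\,dA$, we find $c_P=-4i\kappa$ there. Likewise $c_P=4i\kappa$ at $(e_2,e_1)$. So $\sum n_Pc_P=-8i\kappa$.
\end{proof}

\subsection{Two criteria for integrality}

In this subsection $C$, $Q$ and $u$ are defined over $\Q$.

\begin{proposition}\label{prop:unit}
Let $\mathcal O$ be the local ring of a number field $K$ at a prime above $p$, and let $\mathcal C$ be a proper flat model of $C_K$ over $\mathcal O$. Let $\Sigma$ be a union of disjoint sections in the smooth locus of $\mathcal C\times_{\mathcal O}\mathcal C$. Suppose that every discrete valuation $v$ of $K(D^\pm)$ with $v(\mathcal O)\geq0$ and $v(u)\neq0$ has its centre on $\Sigma$. Then $\xi(u)$ is unramified at $p$.
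\end{proposition}

\begin{proof}
The scheme $\mathcal C\times_{\mathcal O}\mathcal C$ is integral, excellent and three-dimensional. By Cossart--Piltant \cite[Theorem 1.1]{CP}, it has a proper resolution $\mathcal Z$ which is an isomorphism over the regular locus. So $\mathcal Z$ is a regular proper flat model of $X_K$, and the preimage of $\Sigma$ in $\mathcal Z$ is $\Sigma$ itself.

Let $\mathcal E^\pm$ be the normalization of the closure of $D^\pm$ in $\mathcal Z\setminus\Sigma$. By assumption $u$ has no zero or pole on $\mathcal E^\pm$, so it is a unit and defines an element of $K_1'(\mathcal E^\pm)$. Push these two elements to $K_1'(\mathcal Z\setminus\Sigma)$ and subtract. The boundary of the difference lies in $K_0'(\Sigma)$. As $\Sigma$ is a disjoint union of spectra of discrete valuation rings, $K_0'(\Sigma)=K_0'(\Sigma_K)$. The boundary is therefore the difference of the divisors of $u$ on $D^+$ and $D^-$, which is zero.

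By localization, our element lifts to $K_1'(\mathcal Z)=K_1(\mathcal Z)$. The weight two component of the lift agrees with $\pm\xi(u)$ on $X_K\setminus\Sigma_K$. It then agrees with $\pm\xi(u)$ on $X_K$, since restriction to the complement of finitely many points is injective on $\CH^2(-,1)$. Now apply Theorem~\ref{thm:scholl}(2).
\end{proof}

\begin{proposition}\label{prop:automatic}
Suppose that $C$ has genus two and has a model over $\Z_p$ whose special fibre is geometrically irreducible with two rational nodes, exactly one of which is split. Then every class in $H^1_\M(A)$ is unramified at $p$.
\end{proposition}

\begin{proof}
Let $V=V_\ell A$ and $\g=\mathfrak{sp}(V)\cong\Sym^2H^1(A_{\overline\Q},\Q_\ell)(1)$. The restriction of a class to the inertia group $I$ is a Frobenius-invariant element of $H^1(I,\g(1))=\g_I$. Since $\g_I$ is dual to $\g^I$, it suffices to show that $\g$ has no non-zero element $\phi$ invariant under the decomposition group.

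The reduction of $A$ is a torus whose character group has Frobenius eigenvalues $1$ and $-1$. So a Frobenius lift acts on $V$ with the four distinct eigenvalues $\pm1,\pm p$, and $\phi$ preserves the four eigenlines. For each sign $s$, the monodromy operator maps the $s$-line isomorphically to the $sp$-line, so $\phi$ has equal eigenvalues on them. These two lines are also dual under the Weil pairing, so the eigenvalues are opposite. Hence $\phi=0$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}

\subsection{The function $u$}

Let $g$ and $h$ be as in \eqref{eq:family}, and put
\[
\alpha=2a+1,\qquad\beta=9a+5,\qquad\gamma=4\alpha-\beta=-(a+1).
\]
These integers are non-zero, and
\begin{equation}\label{eq:unimodular}
9\alpha-2\beta=-1 .
\end{equation}
We have $h(0)=h(1)=\alpha$ and $h(1/2)=\gamma/4$, so $g$ and $h$ are coprime. In the coordinate $z=2x-1$ we have $\lambda=(z^3-z)/(\gamma+\beta z^2)$. The critical points are the roots of $\beta z^4+(3\gamma+\beta)z^2-\gamma$. They are distinct, because $(3\gamma+\beta)^2+4\beta\gamma=-16\alpha$. So Section~\ref{sec:pencil} applies, and $C_{a,b}$ is the quadratic twist of $C_{1/b}$ by $b$.

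Define functions on $Q$ by
\[
k=\tfrac12(x_1+x_2-1),\qquad\rho=x_1x_2-k .
\]
Then $(x_1-x_2)^2=1-4\rho+4k^2$, and expansion gives
\[
\frac{g(x_1)h(x_2)-g(x_2)h(x_1)}{x_1-x_2}=\alpha(8k^2-2\rho)+2\beta(\rho^2-k^2).
\]
So the equation of $Q$ is
\begin{equation}\label{eq:Q}
\gamma k^2=\rho(\alpha-\beta\rho).
\end{equation}
Put
\[
w=\frac{\gamma(1-x_1+x_2)}{2\rho}-(\gamma-\alpha),\qquad w'=w\circ\sigma .
\]
The function $u$ of \eqref{eq:class} is $w/w'$. We have
\begin{equation}\label{eq:trace}
w+w'=\gamma/\rho-2(\gamma-\alpha),
\end{equation}
and, by \eqref{eq:Q} and \eqref{eq:unimodular},
\begin{equation}\label{eq:norm}
\begin{aligned}
ww'&=\frac{\gamma^2(\rho-k^2)}{\rho^2}-\frac{\gamma(\gamma-\alpha)}{\rho}+(\gamma-\alpha)^2\\
&=\beta\gamma+(\gamma-\alpha)^2=\alpha(9\alpha-2\beta)=-\alpha .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:valuation}
Let $v$ be a valuation of $\Q(Q)$ with $v(\alpha)=0$ and $v(u)\neq0$. Then $(x_1,x_2)$ is $v$-integral and reduces to $(1,0)$ or $(0,1)$. Moreover $\dv(u)=4[(1,0)]-4[(0,1)]$ on $Q$.
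\end{lemma}

\begin{proof}
By \eqref{eq:norm}, $v(w)=-v(w')\neq0$, so $v(w+w')<0$. By \eqref{eq:trace}, $v(\rho)>v(\gamma)\geq0$. Hence $v(\alpha-\beta\rho)=0$, and \eqref{eq:Q} gives $2v(k)=v(\rho)-v(\gamma)>0$. So $x_1x_2=\rho+k$ and $x_1+x_2-1=2k$ have positive valuation. This proves the first assertion, in every residue characteristic.

In particular $\dv(u)$ is supported on $(1,0)$ and $(0,1)$. At $(1,0)$ the function $\rho+k=x_1x_2$ has a simple zero and $\ord\rho=2\ord k>0$. So $\ord\rho=2$. Thus $w'$ has a double pole there, and $u=-\alpha/w'^2$ has a zero of order four. Apply $\sigma$ for the other point.
\end{proof}

By the lemma and \eqref{eq:odd}, $\xi_{a,b}=\xi(u)$ lies in $H^1_\M(A_{a,b})$.

\subsection{Completing the proof of Theorem~\ref{thm:A}}

Let $(a,b)$ be admissible, and let $\mathcal C$ be the double cover of $\PP^1_\Z$ defined by \eqref{eq:family}.

Suppose that $p\nmid\alpha$. The derivative of the sextic at $x=0$ and at $x=1$ is $\alpha$. So $\mathcal C$ is smooth over $\Z_{(p)}$ along the corresponding Weierstrass sections $W_0,W_1$, even when $p=2$. By Lemma~\ref{lem:valuation}, Proposition~\ref{prop:unit} applies with $\Sigma=(W_1,W_0)\sqcup(W_0,W_1)$.

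Suppose that $p\mid\alpha$. Then $p$ is odd, $2\beta\equiv1\pmod p$, and the special fibre is
\[
y^2=x^2(x-1)^2(2x-1)\bigl(\beta+b(2x-1)\bigr).
\]
By admissibility, $4(b-\beta)(b+\beta)\equiv4b^2-1$ is a non-residue, and in particular is non-zero. So the only singularities are nodes at $x=0$ and $x=1$. They split over $\mathbb F_p(\sqrt{b-\beta})$ and $\mathbb F_p(\sqrt{b+\beta})$ respectively, so exactly one is split. Proposition~\ref{prop:automatic} applies.

Thus $\xi_{a,b}$ is unramified everywhere, and it is integral by Theorem~\ref{thm:scholl}(1).

Now fix $a$. In Corollary~\ref{cor:limit}, take $(e_1,e_2)=(1,0)$, $G=\frac14\log|u|$ and $t=1/b$. Then $\kappa=-1$. Twisting by $b$ divides $\delta_t$ by $|b|$. So \eqref{eq:four} gives \eqref{eq:asymp}, and $r_\D(\xi_{a,b})\neq0$ for large $|b|$. By Proposition~\ref{prop:typical}, $A_{a,b}$ is typical for large $|b|$.

Modulo an odd prime $p$, the value $4b^2-1$ is a non-residue for $(p-1)/2$ classes $b$. By the Chinese remainder theorem, there are infinitely many admissible $b$. So the pairs we have found are Zariski dense in the $(a,b)$-plane. Finally, this plane maps to the moduli space with finite fibres: three branch points are fixed at $0,1,1/2$, and the other three determine $(a,b)$. \qed

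\subsection{The exterior square}

We prove Theorem~\ref{thm:B}. Now $h=5x^2-5x+1$ and $b$ is even. The group $H^3_\D$ of $H^1\otimes H^1$ over $\R$ has dimension four. Theorem~\ref{thm:A} accounts for the line coming from $\Sym^2H^1$, so three dimensions remain, in $\wedge^2H^1$. Take for $Q$ the diagonal, and put
\[
u_1=\frac{x-1}{x},\qquad u_2=\frac12\Bigl(\frac{2x-1}{x}\Bigr)^4 .
\]
The classes $\xi(u_1)$, $\xi(u_2)$ and the divisor class $D^+-D^-$ are $\sigma$-invariant. We show that the first two are integral, and that all three have independent images.

\emph{Integrality.} The sections $W_0,W_1$ are disjoint and lie in the smooth locus of $\mathcal C$ over $\Z$. Over $\Z[1/2]$ the same is true of $W_0,W_{1/2}$, since $h(1/2)=-1/4$. So Proposition~\ref{prop:unit} shows that $\xi(u_1)$ is unramified everywhere, and that $\xi(u_2)$ is unramified at odd primes.

At $2$ we change the model. With $T=1/x$ and $\tilde y=yT^3$, the curve is
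\[
\tilde y^2=10T-25T^2+22T^3-8T^4+T^5+b(1-T)^2(2-T)^2 .
\]
Let $K=\Q(i,\varpi)$ with $\varpi^8=2$. Substitute $T=\varpi^2S$ and $\tilde y=5iT+\varpi^5Y$, and divide by $\varpi^{10}$. Since $b$ is even, we obtain an integral equation with reduction
\[
Y^2=S+S^5 .
\]
This curve has a single point above each of $S=0$ and $S=\infty$, and both points are smooth. The Weierstrass points $x=1/2$ and $x=0$ reduce to them. As $u_2=(S-\varpi^6)^4$, Proposition~\ref{prop:unit} applies to this model. So both classes are integral.

\emph{Independence.} Twisting does not affect independence, so we work on $C_t$ with $t=1/b$. For a real polynomial $l$ of degree at most one, put $\omega=l(x)\,dx/y$ and $\eta=\omega\otimes\overline\omega-\overline\omega\otimes\omega$. Then $\eta_Q=\Omega_t$ with $\Omega=2|l/g|^2\,dx\wedge d\overline x$. At a root $e$ of $g$ we have $c_e=-4i\,l(e)^2/g'(e)^2$.

Pair our three classes with $\eta$ and divide by $L^2$, $L^2$ and $L$ respectively. By Lemma~\ref{lem:limit}, the resulting quadratic forms in $l$ tend to non-zero multiples of
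\[
c_1-c_0,\qquad c_{1/2}-c_0,\qquad c_0+c_1+c_{1/2}.
\]
These limits are linearly independent, since the three quadratic forms $l\mapsto l(e)^2$ are. So the three images are independent for large $|b|$. \qed

\section{Pencils from elliptic curves}

We prove Theorem~\ref{thm:C}. Let $E$ be an elliptic curve over $\Q$ with a rational point $T$ of order three and a rational point $P$ of infinite order. The isogeny $E\to E/\langle T\rangle$ induces a map of degree three on $x$-coordinates, with four distinct critical points. Subtract its value at $x(P)$ and write the result as $\lambda=g/h$. The roots of $g$ are the three rational numbers $x(P+jT)$. We identify $E$ with $Q$ by
\[
z\longmapsto\bigl(x(z),x(z+T)\bigr),
\]
and then $\sigma(z)=-z-T$.

For $S\in E$ put $t(S)=-\lambda(x(S))$ and $Z_S=[S]-[\sigma S]$. When $C_{t(S)}$ has genus two, both $Z_P$ and $Z_S$ are supported on special points. The class of $Z_S$ in $\operatorname{Pic}^0(E)=E$ is $2S+T$. Let $G_E$ be the Green function of $E(\C)$, with singularity $\log|z|$ at the origin. Then
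\[
G_S(z)=G_E(z-S)-G_E(z-\sigma S)
\]
is harmonic with logarithmic singularities along $Z_S$, and is odd under $\sigma$.

Take $S=mP$. The divisor $3(mZ_P-Z_S)$ is principal, say equal to $\dv(w)$ with $w\in\Q(E)$. Put $u=w/(w\circ\sigma)$. Then $\log|u|=6(mG_P-G_S)$, since both sides are odd and have the same singularities. By \eqref{eq:odd} and \eqref{eq:four}, we obtain a class $\xi(u)\in H^1_\M(\operatorname{Jac}C_{t(S)})$ with
\begin{equation}\label{eq:two}
R(\xi(u),\delta)=24\Bigl(m\int_EG_P\,\delta_{t(S)}-\int_EG_S\,\delta_{t(S)}\Bigr).
\end{equation}

By Corollary~\ref{cor:limit}, there is a compact arc $J\subseteq E(\R)$, close to $P$ but not containing it, such that for $S\in J$ the curve $C_{t(S)}$ has genus two and the first integral has absolute value at least one. The second integral is bounded for $S\in J$. Indeed $G_S$ is bounded in $L^3$, and the density of $\delta_{t(S)}$, whose singularities have the form $1/|z-z_0|$, is bounded in $L^{3/2}$.

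The multiples of $P$ are dense in the component of $E(\R)$ containing $P$, so $mP\in J$ for infinitely many $m$. By \eqref{eq:two} and Proposition~\ref{prop:typical}, all but finitely many of these $m$ give a typical Jacobian with non-zero regulator.

It remains to vary $(E,T,P)$. Write $E$ as $y^2+a_1xy+a_3y=x^3$ with $T=(0,0)$. We may choose $a_1$ and the coordinates of $P$ freely and solve for $a_3$. By Mazur's bound on rational torsion~\cite{Maz}, $P$ has infinite order for all rational choices outside a proper closed subset. So the quadruples $(E,T,P,S)$ found above are Zariski dense in the variety of all such quadruples.

This variety dominates the moduli space of genus two curves. Indeed, a general complex sextic is a product of two cubics whose ratio has four distinct critical points. The Galois closure of this ratio is a curve of genus one, on which the elements of order three act by translations. Taking as origin a fixed point of a transposition identifies the $x$-line with $E/\pm1$, and the zero sets of the two cubics with $\{x(P+jT)\}$ and $\{x(S+jT)\}$ for some $P$ and $S$. \qed

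\section{Very general abelian varieties}

We prove Theorem~\ref{thm:D}. Spread out $A$ and a class $\xi\in H^1_\M(A)$ over a variety defined over $\overline\Q$. This variety dominates the moduli space. After adding a level structure, shrinking, and cutting by hypersurfaces through the given point, we obtain a connected complex base $S$ which is \'etale over the moduli space. Its monodromy group has finite index in $\operatorname{Sp}_{2n}(\Z)$.

Let $V$ be the local system $\Sym^2H^1$ on $S$. The regulator of $\xi$ is the image of a normal function $\nu$ with values in $V_\C/(F^2+V_\Q(2))$. Its local holomorphic lifts $q$ satisfy Griffiths transversality, $\nabla q\in F^1\otimes\Omega^1_S$; see \cite{Col,MS}. We show that $\nu=0$.

Use the period matrix $\tau$ as a local coordinate. View $V_\C$ as the space of symmetric bilinear forms on $H_1=\C^n\oplus\C^n$, and put $\Lambda_\tau=\{(\tau v,v)\}$. Then $F^1$ consists of the forms vanishing on $\Lambda_\tau\times\Lambda_\tau$, and $F^2$ of the forms whose radical contains $\Lambda_\tau$.

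\begin{lemma}
A local section $q$ with $\nabla q\in F^1\otimes\Omega^1$ is congruent modulo $F^2$ to a unique flat section.
\end{lemma}

\begin{proof}
The class of $q$ modulo $F^2$ is determined by the symmetric matrix $\Phi(\tau)$ and the matrix $B(\tau)$ given by
\[
q\bigl((\tau v,v),(\tau v,v)\bigr)=v\cdot\Phi v,\qquad q\bigl((x,0),(\tau v,v)\bigr)=x\cdot Bv .
\]
For $w\in\C^n$, let $\partial_w$ be differentiation in the direction of the symmetric matrix $ww^{\mathsf T}$. These directions span the tangent space. Transversality says that
\[
v\cdot(\partial_w\Phi)v=2(w\cdot v)(w\cdot Bv).
\]
Since $\partial_w$ and $\partial_{w'}$ commute,
\begin{equation}\label{eq:second}
(w\cdot v)\bigl(w\cdot(\partial_{w'}B)v\bigr)=(w'\cdot v)\bigl(w'\cdot(\partial_wB)v\bigr).
\end{equation}
It follows that $\partial_wB$ kills every $v$ with $w\cdot v=0$. So $\partial_wB=c(w)w^{\mathsf T}$ for some vector $c(w)$. The entries $c_i(w)w_j$ are quadratic polynomials in $w$ and $n\geq2$, so $c(w)=Ew$ for a matrix $E(\tau)$. By \eqref{eq:second}, $E$ is symmetric.

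Differentiating again gives $(\partial_{w'}E)ww^{\mathsf T}=(\partial_wE)w'w'^{\mathsf T}$. For independent $w,w'$ both sides must vanish, so $E$ is constant. Integrating,
\[
B=E\tau+B_0,\qquad\Phi=\tau E\tau+\tau B_0+B_0^{\mathsf T}\tau+\Phi_0
\]
with constant $B_0,\Phi_0$. These are the matrices attached to the constant quadratic form $x\cdot Ex+2x\cdot B_0v+v\cdot\Phi_0v$. Uniqueness holds because the spaces $\Lambda_\tau$ span $H_1$ as $\tau$ varies in an open set.
\end{proof}

So $\nu$ lifts to a flat section $q_0\in V_\C$ on the universal cover of $S$. By uniqueness, its class in $V_\C/V_\Q(2)=V_\Q\otimes_\Q\C/\Q(2)$ is invariant under monodromy. Since $V_\Q$ has no non-zero invariants, this class is zero. Hence $\nu=0$. \qed

\section{Trinomial curves}

We prove Theorem~\ref{thm:E}. Put $N=2n+1$ and $f=x^N+\epsilon x^{N-1}-1$.

\subsection{A rational correspondence}

The off-diagonal part of $\{f(x_1)=f(x_2)\}$ is parametrized by
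\[
x_1=-\epsilon\,\frac{s^{N-1}-1}{s^N-1},\qquad x_2=sx_1 .
\]
We take $Q$ to be the $s$-line and $\theta=1$. Below, $\zeta$ and $\zeta'$ denote $N$th roots of unity different from $1$, and $e$ denotes any $N$th root of unity.

Put $s=\zeta+\epsilon z$. As $\epsilon\to0$ with $z$ fixed, $(x_1,x_2)$ tends to $(x,\zeta x)$, where $x=(\zeta-1)/(Nz)$. So for small $\epsilon$ there are special points
\[
s_{\zeta,e}=\zeta+\epsilon\Bigl(\frac{\zeta-1}{Ne}+o(1)\Bigr).
\]
We use the constant function $2$ and the functions
\[
u_{\zeta,e}=\frac{s-s_{\zeta,e}}{s-s_{\zeta,1}},\qquad v_{\zeta,\zeta'}=\frac{s-s_{\zeta,1}}{s-s_{\zeta',1}} .
\]
They give classes defined over $\overline\Q$.

Let $\omega_i=x^{i-1}dx/y$ for $1\leq i\leq n$. A general $(1,1)$-class in $H^1\otimes H^1$ is
\[
\eta=\sum_{i,j}\bigl(a_{ij}\,\omega_i\otimes\overline{\omega}_j-b_{ij}\,\overline{\omega}_j\otimes\omega_i\bigr),\qquad a_{ij},b_{ij}\in\C .
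\]
Keep the coefficients fixed as $\epsilon$ varies, and put
\[
\eta_\zeta=\sum_{i,j}\bigl(a_{ij}\zeta^{-j}+b_{ij}\zeta^i\bigr)\mu_{ij},\qquad\mu_{ij}=\frac{x^{i-1}\overline x^{\,j-1}\,dx\wedge d\overline x}{|x^N-1|}.
\]

\begin{lemma}\label{lem:trinomial}
As $\epsilon\to0$,
\begin{gather*}
\int_Q\eta_Q\longrightarrow\sum_\zeta\int_\C\eta_\zeta,\qquad
\frac{1}{\log|\epsilon|}\int_Q\log|v_{\zeta,\zeta'}|\,\eta_Q\longrightarrow\int_\C\eta_\zeta-\int_\C\eta_{\zeta'},\\
\int_Q\log|u_{\zeta,e}|\,\eta_Q\longrightarrow\int_\C\log\Bigl|\frac{x-e}{x-1}\Bigr|\,\eta_\zeta .
\end{gather*}
\end{lemma}

\begin{proof}
Divide the $s$-line into the cells $U_\zeta$ of points nearest to each $\zeta$, and use the coordinate $z$ on $U_\zeta$. These rescaled cells exhaust the $z$-plane, and $\eta_Q\to\eta_\zeta$ almost everywhere. The function $\log|u_{\zeta,e}|$ tends to $\log|(x-e)/(x-1)|$ on $U_\zeta$ and to $0$ on the other cells. For $\zeta\neq\zeta'$, the function $\log|v_{\zeta,\zeta'}|/\log|\epsilon|$ tends to $1$ on $U_\zeta$, to $-1$ on $U_{\zeta'}$, and to $0$ on the other cells. So it suffices to prove uniform integrability with respect to the Fubini--Study measure $\mu$ in $z$.

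By the Cauchy--Schwarz inequality, $|\eta_Q|\ll\sum_{j=1,2}x_j^*(M\mu)$, where
\[
M(x)=(1+|x|^2)^{n+1}/|f(x)| .
\]
The function $M$ is bounded in $L^{3/2}(\mu)$ for small $\epsilon$. Each $x_j/\epsilon$ is a fixed rational function of $s$ whose only pole in the closure of $U_\zeta$ in $\PP^1$ is a simple pole at $\zeta$. Hence on $U_\zeta$
\[
x_j^*\mu\ll\frac{|\epsilon|^2\,|ds\wedge d\overline s|}{(|\epsilon|^2+|s-\zeta|^2)^2}\ll\mu(z).
\]
Since $x_j$ has degree $N-1$, the density of $\eta_Q$ is therefore bounded in $L^{3/2}(\mu(z))$.

The functions $\log|z-z_0|-\log^+|z_0|$ are bounded in $L^6(\mu)$ uniformly in $z_0$. So $\log|u_{\zeta,e}|$ and $\log|v_{\zeta,\zeta'}|/\log|\epsilon|$ are bounded in $L^6$ on every cell. By H\"older's inequality all the integrands are bounded in $L^{6/5}$, as required.
\end{proof}

\subsection{Completing the proof}

Spanning is an open condition. By \eqref{eq:four}, it is therefore enough to show that if all the limits in Lemma~\ref{lem:trinomial} vanish, then all $a_{ij}$ and $b_{ij}$ vanish. We use the fact that the $2n$ functions $\zeta\mapsto\zeta^{\pm i}$, $1\leq i\leq n$, are linearly independent on the non-trivial $N$th roots of unity.

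The first two limits give $\int\eta_\zeta=0$ for every $\zeta$. By rotational symmetry $\int\mu_{ij}=0$ for $i\neq j$, while $\int\mu_{ii}\neq0$. Hence $a_{ii}=b_{ii}=0$.

Put $m_{ij}=\int\log|x-1|\,\mu_{ij}$. The third limit says that
\[
\int\log|x-e|\,\eta_\zeta=\sum_{i,j}\bigl(a_{ij}\zeta^{-j}+b_{ij}\zeta^i\bigr)e^{i-j}m_{ij}
\]
is independent of $e$. Separating the characters of $e$, and then those of $\zeta$, gives $a_{ij}m_{ij}=b_{ij}m_{ij}=0$ for $i\neq j$.

To see that $m_{ij}\neq0$, expand in Fourier series on a circle $|x|=r\neq1$. Every non-constant coefficient of $\log|x-1|$ is strictly negative. By the binomial series, the coefficients of $|x^N-1|^{-1}$ are positive at multiples of $N$ and zero elsewhere. So every coefficient of the product at a frequency not divisible by $N$ is strictly negative. As $0<|i-j|<N$, integration over $r$ gives $m_{ij}\neq0$. This proves surjectivity.

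Finally, the substitution $x=\epsilon X$ turns $f=0$ into $X^N+X^{N-1}=\epsilon^{-N}$. The monodromy group of $X^N+X^{N-1}$ contains an $N$-cycle, an $(N-1)$-cycle and a transposition, so it is $S_N$. This is unchanged by a cyclic base extension of odd degree, so $f$ has Galois group $S_N$ over $\Q(\epsilon)$. By Hilbert's irreducibility theorem, the same holds over $\Q$ for infinitely many $\epsilon$ with $1/\epsilon\in\Z$. By Zarhin~\cite{Zar}, the Jacobian of $y^2=f(x)$ is typical whenever $f$ has degree $N\geq5$ and Galois group $S_N$. \qed

\end{document}
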